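\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conv}[theorem]{Convention}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathbb M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Kalg}{K^{\operatorname{alg}}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\ord}{\operatorname{ord}}
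\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Algebraic difference equations for incommensurable shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Puiseux series at infinity which satisfy algebraic, not necessarily linear, difference equations for several shifts $x\mapsto x+h$. We show that a series which satisfies such equations, of any orders, for two shifts with irrational ratio is an algebraic function. More generally, the fields of difference-algebraic series attached to pairwise incommensurable shifts, together with the field of differentially algebraic series, are algebraically independent over the algebraic functions. We illustrate the theorem with the first discrete Painlev\'e equation.
\end{abstract}

\maketitle

\section{Introduction}

A transcendental function seldom obeys two unrelated functional equations. There are familiar exceptions: if $f(x)$ is $2^x$ or $\wp(x)$, then $f(x)$ and $f(x+h)$ are algebraically dependent for every $h$. Neither function has an expansion in powers of $x$ at infinity. Among such expansions, one equation at a time has plenty of transcendental solutions. The asymptotic series of $(\log\Gamma)''$ solves $y(x+1)=y(x)-x^{-2}$, and a series beginning with $\sqrt{x/3}$ solves the nonlinear equation $y(x+1)+y(x)+y(x-1)=x/y(x)$.

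For \emph{linear} difference equations over $\C(x)$ the principle has been made precise. Sch\"afke and Singer~\cite{SS} show that a series in $\C((1/x))$ is rational if it satisfies linear difference equations for two shifts with irrational ratio, or a linear difference equation and a linear differential equation. Adamczewski, Dreyfus and Hardouin~\cite{ADH} allow the differential equation to be nonlinear. With Wibmer~\cite{ADHW}, they prove that solutions of linear equations for two such shifts are algebraically independent unless one of them is rational. The last two results rest on the Galois theory of linear difference equations. The published nonlinear results of this kind that we know concern special equations of order one, as in~\cite{Nishioka} and, for Mahler operators,~\cite{MNS}.

Li and Scanlon~\cite{LS} ask which nonlinear difference equations can be added to a given differential equation, and they study the question for minimal types in abstract difference-differential fields. They also point out that theorems like that of~\cite{ADH} depend on the field in which solutions are sought. In this paper we work in the field of Puiseux series at infinity. We allow any number of shifts, and equations of any order and degree.

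Let $K=\C(x)$ and $\cP=\bigcup_m\C((x^{-1/m}))$. For $h\neq0$, let $\cS_h$ be the field of all $f\in\cP$ satisfying some nontrivial polynomial equation
\[
P\bigl(x,f(x),f(x+h),\ldots,f(x+rh)\bigr)=0 .
\]
We treat the derivation as the limiting case, and let $\cS_0$ be the field of differentially algebraic series.

\begin{theorem}\label{thm:main}
Let $h_1,\ldots,h_k$ be complex numbers, at most one of them zero, such that the ratio of any two nonzero ones is irrational. Then $\cS_{h_1},\ldots,\cS_{h_k}$ are algebraically independent over $\Kalg$. In particular, a series satisfying algebraic difference equations for two incommensurable shifts is algebraic.
\end{theorem}

The main point is to show that a common solution of two equations converges, after an automorphism of $\C$ has been applied to its coefficients. Linearizing along the solution gives directions of three kinds.
\begin{itemize}
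\item Some behave like powers $x^\alpha$. They cause no divergence.
\item Some are multiplied by the two operators by constants which are not both trivial. They can cause divergence only if a single exponential $e^{\omega x}$ has both constants as multipliers. The Gelfond--Schneider and Hermite--Lindemann theorems let us exclude this.
\item Some behave like $e^{\sqrt x}$. Equations with convergent coefficients can have divergent common solutions on this account (Example~\ref{ex:divergent}). We show that algebraic equations cannot, by working at a prime $p$ modulo which the ratio of the shifts does not lie in $\mathbb F_p^\times$.
\end{itemize}
A separate argument shows that a convergent solution of a single algebraic difference equation is algebraic.

Several tools are borrowed. Lemma~\ref{lem:willis} is an argument of Willis~\cite{Willis}, whose theory was connected with difference fields by Chatzidakis and Hrushovski~\cite{CH}. The use of $p$-th powers in Section~\ref{sec:formal} is modelled on $p$-curvature~\cite{Katz}, and Lemma~\ref{lem:greenberg} is a variant of Greenberg's approximation theorem~\cite{Greenberg}. The derivation $\nabla$ of Section~\ref{sec:growth} is in the spirit of~\cite{Borinsky}. Section~\ref{sec:borel} uses convolution equations as in~\cite{Braaksma} and an estimate of Domar~\cite{Domar}. Its ancestor is the theorem of \'Ecalle and Liverpool that a parabolic germ with convergent iterates of two incommensurable orders embeds in a flow~\cite{Ecalle,Liverpool}.

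Section~\ref{sec:background} puts the equations in normal form. Section~\ref{sec:convergent} treats convergent solutions, and Sections~\ref{sec:formal} and~\ref{sec:convergence} prove convergence. In Section~\ref{sec:examples} we finish the proof and give examples. Section~\ref{sec:counterpoint} shows the limits of the theorem.

\section{Background on difference-differential algebra and normal systems}
\label{sec:background}

Write $\delta=d/dx$, and let $\sigma_h=e^{h\delta}$ be the automorphism $x\mapsto x+h$ of $\cP$. Put $D_h=(\sigma_h-1)/h$ for $h\ne0$, and $D_0=\delta$. These operators commute, and
\begin{equation}\label{eq:leibniz}
D_h(fg)=f\,D_hg+g\,D_hf+h\,D_hf\,D_hg .
\end{equation}

\begin{remark}\label{rk:finite}
A series lies in $\cS_h$ if and only if it lies in an algebraically closed, $D_h$-stable field $\Omega\supseteq K$ of finite transcendence degree. Comparing transcendence degrees shows that then $\sigma_h\Omega=\Omega$. Thus $\cS_h$ is an algebraically closed field, stable under every shift. If $f\in\cS_1\cap\cS_h$, then the series $D_1^iD_h^jf$ generate a field of finite transcendence degree, so one $\Omega$ serves for both operators.
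\end{remark}

\begin{conv}
Until Section~\ref{sec:examples}, $h$ is either zero or a complex number not in $\Q$. We write $t=x^{-1/m}$ for an integer $m\geq1$, and $\ord$ is the $t$-adic order. An operator on a module $N$ \emph{raises the order by $e$} if it maps $t^kN$ into $t^{k+e}N$ for all $k$. Both $D_1$ and $D_h$ raise the order by $m$ on $\C[[t]]$.
\end{conv}

\begin{definition}
Let $R=\C[[t,U_1,\ldots,U_n]]$, with maximal ideal $\fm$. A \emph{normal system} is a pair of commuting continuous $\C$-linear operators $A,B$ on $R$, extending $D_1,D_h$ and satisfying the corresponding rules~\eqref{eq:leibniz}, together with polynomials $a_i,b_i\in\C[t]$, such that:
\begin{enumerate}
\item[(N1)] $AU_i\equiv a_iU_i$ and $BU_i\equiv b_iU_i$ modulo $t^mR$;
\item[(N2)] $1+a_i(0)\ne0$ and $1+hb_i(0)\neq0$, and if $a_i(0)=b_i(0)=0$ then $b_i-a_i\in(ta_i,t^m)$;
\item[(N3)] all coefficients of all $AU_i$ and $BU_i$ lie in one finitely generated ring.
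\end{enumerate}
The system is \emph{algebraic} if the $AU_i$ and $BU_i$ are algebraic over $\C(t,U)$. A \emph{solution} is a tuple $u\in(t\C[[t]])^n$ such that the evaluation $\ev_u:R\to\C[[t]]$ carries $A,B$ to $D_1,D_h$. We write $g(u)$ for $\ev_u(g)$.
\end{definition}

We use the standard facts that algebraic power series converge, have their coefficients in a finitely generated ring, and are closed under differentiation and composition; see~\cite{Rond}.

\begin{prop}\label{prop:normal}
If $\cS_1\cap\cS_h\ne\Kalg$, then some algebraic normal system with $n\geq1$ has a solution whose coordinates lie in $\cS_1$ and are algebraically independent over $K$.
\end{prop}

We first treat the linear problem.

\begin{lemma}\label{lem:flag}
Let $M$ be a finite-dimensional $\cP$-vector space with a semilinear bijection $\sigma_1$, commuting with a connection $\delta$ if $h=0$, or with a semilinear bijection $\sigma_h$ if $h\ne0$. Then $D_1$ and $D_h$ are triangular in a common basis of $M$. The diagonal entries $a_i,b_i$ have degree at most zero in $x$ and satisfy \textup{(N2)}.
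\end{lemma}

\begin{proof}
By induction it suffices to find one stable line. Every nonzero differential or difference module over $\cP$ has a submodule of dimension one \cite[Chapter 3]{vdPS-diff}, \cite[Chapter 6]{vdPS}. So there is $v\neq0$ with $\delta v=bv$, respectively $\sigma_hv=\beta v$.

The lines spanned by the $\sigma_1^kv$ cannot be pairwise non-isomorphic for $D_h$. Hence for some $k\geq1$ and $g\in\cP^\times$ we have
\[
\sigma_1^kb-b=\delta g/g,\qquad\text{respectively}\qquad \sigma_1^k\beta/\beta=\sigma_hg/g .
\]
The first equation forces $\deg b\leq0$. In the second, the coefficients of $1/x$ give $k\deg\beta=h\deg g$, so $\deg\beta=0$ because $h\notin\Q$.

It follows that $\sigma_1b-b$, respectively $\sigma_1\beta/\beta-1$, has degree less than $-1$. So the displayed equation can be solved for $k=1$ with $\deg g=0$. Then $g^{-1}\sigma_1$ preserves the finite-dimensional $\C$-space of solutions of $\delta v=bv$, respectively $\sigma_hv=\beta v$. An eigenvector spans a stable line. On it $1+a$ is a nonzero constant multiple of $g$, and $1+hb=\beta$ if $h\neq0$.

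Commutation on this line reads $D_ha/(1+a)=D_1b/(1+hb)$. If $a$ and $b$ have negative degree, then $\delta a$ and $\delta b$ have the same leading term, and so do $a$ and $b$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:normal}]
Take $\Omega\ne\Kalg$ as in Remark~\ref{rk:finite}, with transcendence basis $y=(y_1,\ldots,y_n)$. Let $M$ be the space of K\"ahler differentials of $\Omega/\Kalg$, tensored with $\cP$. The operators act on $M$ and commute with $d$. Take the basis $e$ given by Lemma~\ref{lem:flag}. Choose $m$ so that $y$ and the matrix $P$ with $e=P\,dy$ have entries in $\C((t))$.

Multiply the $e_i$ by suitable powers of $t$. This changes the diagonal entries only modulo $t^m$, and it makes the matrices of $D_1,D_h$ congruent to $\diag(a_i),\diag(b_i)$ modulo $t^m$. These congruences persist under a small change of $P$. So we may take $P$ over $\C[t,t^{-1}]$ and replace $y$ by $Py$. Now $e=dy$.

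Let $w$ be one of the $D_1y_i$ or $D_hy_i$. Replace $y$ by $y+V$ in its minimal polynomial over $\C(t,y)$. Hensel's lemma gives a root
\[
\widetilde w(V)=w+\sum_j\frac{\partial w}{\partial y_j}V_j+\sum_{|I|\geq2}w_IV^I,\qquad\ord w_I\geq-C|I| .
\]
Take $L\geq2C+m$ and write $y=y^0+t^Lu$, with $y^0$ a Laurent polynomial and $u\equiv0\pmod{t^m}$. Define $BU$ through~\eqref{eq:leibniz} by the requirement
\[
B(y_i^0+t^LU_i)=\widetilde{D_hy_i}\bigl(t^L(U-u)\bigr),
\]
and define $AU$ in the same way. The right side is an algebraic series whose terms with $|I|\geq2$ have order at least $L+m$. Subtracting the same identity at $U=u$ and dividing by $t^L$ gives (N1), with $a_i,b_i$ truncated modulo $t^m$. Condition (N3) holds by algebraicity, and $u$ is a solution by construction.

Finally, $\ev_u$ is injective on algebraic series, since $t,u_1,\ldots,u_n$ are algebraically independent. It kills $ABU_i-BAU_i$. So $A$ and $B$ commute.
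\end{proof}

\section{Algebraicity of convergent solutions}
\label{sec:convergent}

Only one shift, $\sigma=\sigma_1$, appears in this section.

\begin{theorem}\label{thm:convergent}
A convergent series in $\cS_1$ is algebraic over $K$.
\end{theorem}

We need one lemma, which is a form of the compactness of Willis' group $\mathcal L$~\cite{Willis}.

\begin{lemma}\label{lem:willis}
Let $\sigma$ extend to an automorphism of a field $\Omega\supseteq K$. Let $y$ be a finite tuple from $\Omega$ which is interalgebraic with $\sigma y$ over $K$. Let $H$ be the group of those $g\in\operatorname{Aut}(\Omega/K)$ which fix $\sigma^ky$ for all but finitely many $k\in\Z$. Then the orbit $Hy$ is finite.
\end{lemma}

\begin{proof}
Let $H_j\leq H$ consist of the elements fixing $\sigma^ky$ for all $k\leq-j$. The $H_j$ increase to $H$, and $H_{j+1}=\sigma^{-1}H_j\sigma$. Each orbit $H_jy$ is finite, since $y$ is algebraic over $K(\sigma^{-j}y)$. In particular $H_1$ is a finite union of cosets $g_iH_0$, and so $H_{j+1}=\bigcup_i\sigma^{-j}g_i\sigma^jH_j$.

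For $j$ at least some $N$, all the $\sigma^{-j}g_i\sigma^j$ fix $y$. Hence $H=\operatorname{Stab}_H(y)H_N$. Taking inverses gives $H=H_N\operatorname{Stab}_H(y)$, so $Hy=H_Ny$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convergent}]
Let $f$ be such a series. For suitable $r$, the tuple $y=(f,\ldots,\sigma^{r-1}f)$ is interalgebraic with $\sigma y$. It is holomorphic on a domain $|x|>\rho_0$ cut along the negative imaginary axis. All the $\sigma^ky$ are therefore holomorphic on the half-plane $\operatorname{Im}x>\rho_0$. Fix $x_0$ in that half-plane and work in an algebraic closure of the field of meromorphic germs at $x_0$. Let $\Omega$ be the algebraic closure of $K(y)$ there, and extend $\sigma$ from $K(\sigma^ky:k\in\Z)$ to $\Omega$.

For $\rho>|x_0|$, let $\mathcal M_\rho$ be the field of meromorphic functions on $|x|<\rho$. It contains $\sigma^ky$ whenever $|k|>\rho+\rho_0$. So $\Omega$ is algebraic over $\mathcal M_\rho$, and every automorphism over $\mathcal M_\rho$ restricts to an element of $H$. The conjugates of $f$ over $\mathcal M_\rho$ thus lie in the finite set $Hf$, which does not depend on $\rho$.

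The minimal polynomial of $f$ over $\mathcal M_\rho$ divides the one over $\mathcal M_{\rho'}$ for $\rho<\rho'$. It is therefore eventually constant in $\rho$. Its coefficients are meromorphic on $\C$ and lie in $\Omega$. Being algebraic over the convergent series $y$, they are bounded by a power of $|x|$ near infinity. So they are rational.
\end{proof}

\section{The locus on which the two operators agree}
\label{sec:formal}

Fix a normal system with a solution $u$. Put
\[
L_h(T)=\sum_{k\geq1}(-h)^{k-1}T^k/k,
\]
so that $L_0(T)=T$, and $L_h(D_h)=\delta=L_1(D_1)$ on $\C[[t]]$.

Decompose each $R/\fm^N$ into joint generalized eigenspaces of $(A,B)$. Let $\Phi$ act by
\[
\eta=L_1(A)-L_h(B)
\]
on the generalized eigenspace of $(0,0)$, and by the identity on the others. In the limit we obtain a continuous operator $\Phi$ on $R$. It commutes with passage to stable quotients and it vanishes on $\C[[t]]$, so $\ev_u\circ\Phi=0$.

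Let $\fF$ be the ideal generated by $\Phi(R)$. Put $V=U-u$ and $\widehat R=\C((t))[[V]]\supseteq R$. Call an index $i$ \emph{central} if $a_i\equiv b_i\equiv0\pmod{t^m}$.

\begin{theorem}\label{thm:formal}
There are series $\varphi_i\in tR$ in $t$ and the central variables, one for each non-central $i$, and there is $\chi\in R$, such that the ideal $J=(U_i-\varphi_i)$ satisfies
\[
\ev_u(J)=0,\qquad\chi J\subseteq\fF,\qquad\chi\notin\fF\widehat R .
\]
\end{theorem}

Roughly speaking, some component of the zero set of $\fF$ through $u$ lies in the center manifold defined by $J$. The proof uses three lemmas. The first constructs center manifolds.

\begin{lemma}\label{lem:graph}
Let $D$ be $A$ or $B$, let $c_i$ be the corresponding polynomials $a_i$ or $b_i$, and let $1\leq e\leq m$. Let $U''$ consist of the $U_i$ with $\ord c_i<e$, and let $U'$ be the other variables. There are $\varphi_i\in t\C[[t,U']]$, for $U_i\in U''$, with coefficients in a finitely generated ring and with the following properties. The ideal $J$ generated by the $Z_i=U_i-\varphi_i$ is stable under $A$ and $B$, it is killed by $\ev_u$, and
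\[
c_i\varphi_i\in t^eR,\qquad DZ_i\equiv c_iZ_i\pmod{t^eJ}.
\]
The quotient $R/J=\C[[t,U']]$ is a normal system with the same $a_j,b_j$ and with solution $u'$.
\end{lemma}

\begin{proof}
Write $DU_i=c_iU_i+r_i$ with $r_i\in t^mR$, and let $s_\varphi$ be the substitution $U''=\varphi$. By (N1), $D$ maps $t^k\C[[t,U']]$ into $t^{k+e}R$. The ideal $J$ is $D$-stable exactly when
\[
\varphi_i=c_i^{-1}s_\varphi(D\varphi_i-r_i).
\]
Since $\ord c_i<e$, the right side is a $t$-adic contraction on tuples from $t\C[[t,U']]$. It is defined over a finitely generated ring. This gives $\varphi$, and $c_i\varphi_i\in t^eR$. Now $DZ_i-c_iZ_i$ lies in $t^eR\cap J=t^eJ$. So $DZ=MZ$ for a matrix $M\equiv\diag(c_i)\pmod{t^e}$.

Let $\psi$ be either $\ev_u$ or $s_\varphi\circ D'$, where $D'$ is the other operator. Then $\psi$ commutes with $D$, and $D$ raises the order by $e$ on its target. By~\eqref{eq:leibniz}, $D\psi(Z)=M'\psi(Z)$ with $M'\equiv\diag(c_i)\pmod{t^e}$. Suppose that $\psi(Z)\neq0$, and let $\psi(Z_i)$ have the least order $k$. The $i$-th entry on the left has order at least $k+e$, while on the right it has order $k+\ord c_i<k+e$. Hence $\psi(Z)=0$, which proves the remaining claims.
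\end{proof}

\begin{lemma}\label{lem:primes}
There are an infinite set $\mathbf P$ of primes and absolute values $|\cdot|_p$ on $\C$, extending the $p$-adic ones for $p\in\mathbf P$, such that $|1-h^{p-1}|_p=1$ for $p\in\mathbf P$, and such that every $c\in\C^\times$ has $|c|_p=1$ for almost all $p\in\mathbf P$.
\end{lemma}

\begin{proof}
Fix a transcendence basis of $\C$, containing $h$ if $h$ is transcendental. Take the Gauss norm for this basis and extend it to $\C$. The minimal polynomial of $c$ shows that $|c|_p=1$ for almost all $p$. If $h$ is algebraic and irrational, Chebotarev's theorem gives infinitely many primes of $\Q(h)$ at which the residue of $h$ is outside the prime field. In that case we start from those absolute values on $\Q(h)$.
\end{proof}

From now on $p\in\mathbf P$, and $O_p\subseteq\C$ is the valuation ring. For $0<\kappa<m$ and any tuple of variables $Y$, put
\[
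\cO_{p,\kappa}=\Bigl\{\sum g_{jI}t^jY^I:\ |g_{jI}|_p\leq p^{\lfloor j/\kappa p\rfloor}\text{ for all }j,I\Bigr\}.
\]
This is a ring. It is closed under $\partial/\partial Y_i$, under adic limits, and under substituting for $Y$ its own elements without constant term.

Let $\cB$ consist of the series which, for every $\kappa<m$, lie in $\cO_{p,\kappa}$ for almost all $p$. It contains the polynomials. Moreover, $t^eg\in\cB$ implies $g\in\cB$ for a power series $g$. Indeed, $\lfloor(j+e)/\kappa'p\rfloor\leq\lfloor j/\kappa p\rfloor$ as soon as $(\kappa'-\kappa)p\geq e$.

\begin{lemma}\label{lem:greenberg}
Let $F_1,\ldots,F_r\in\cB$ be series in $t,U$ vanishing at $u\in(t\C[[t]])^n$. There are a continuous $\C[[t]]$-algebra map $\pi:\C[[t,U]]\to\C[[t,Y]]$ and a tuple $y$ from $t\C[[t]]$ such that $\pi(U_i)\in\cB$, $\pi(F_l)=0$ and $\ev_y\circ\pi=\ev_u$.
\end{lemma}

\begin{proof}
We argue by induction on $n$. If all $F_l$ are zero, take the identity. Otherwise some partial derivative $G$ of some $F_l$, possibly of order zero, has $G(u)=0$ and nonzero gradient at $u$. Say that $(\partial G/\partial U_n)(u)$ has the least order $e$ among the entries of the gradient.

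Write $u=w+t^{e+1}y$, with $w$ polynomial and $y\equiv0\pmod t$. By Taylor's formula at $u$, the series
\[
\widetilde G=t^{-2e-1}G(t,w+t^{e+1}Y)
\]
is congruent modulo $t$ to a linear form $\sum c_jY_j$ with $c_n\neq0$. It lies in $\cB$. Iterating $Y_n\mapsto Y_n-\widetilde G/c_n$ solves $\widetilde G=0$ by a series $Y_n=g(t,Y_1,\ldots,Y_{n-1})\in\cB$. By uniqueness, $y_n=g(t,y_1,\ldots,y_{n-1})$. Substituting in the $F_l$ gives the same problem in $n-1$ variables.
\end{proof}

We can now prove the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:formal}]
Apply Lemma~\ref{lem:graph} with $e=1$, first to $A$ and then to $B$. This gives a normal system $R_1=R/J_1$ retaining the variables with $a_i(0)=b_i(0)=0$. The joint eigenvalues on $J_1/\fm J_1$ are the other pairs $(a_i(0),b_i(0))$. So $\Phi$ is the identity there, and $J_1\subseteq\fF$ by Nakayama's lemma.

On $R_1$, both operators raise the order by one and $\Phi=\eta$. The logarithm of an automorphism is a derivation, so $\eta$ is a derivation, with $\eta t=0$.

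Now apply Lemma~\ref{lem:graph} to $A$ on $R_1$, with $e=m$. We get $J_2=(Z_1,\ldots,Z_r)$ and $R_2=R_1/J_2$. By (N2), the remaining variables are the central ones. Let $J$ be the kernel of $R\to R_2$. It has generators of the stated form.

On $R_2$, both operators raise the order by $m$. The $k$-th term of $\eta U_j\in R_2$ thus has order at least $km$, and for almost all $p$ it is $p$-integral apart from the factor $1/k$. Since $v_p(k)\leq\lfloor k/p\rfloor$, we have $\eta U_j\in\cB$. Apply Lemma~\ref{lem:greenberg} to these series and compose with $R\to R_2$. We obtain $\pi:R\to\C[[t,Y]]$ killing $J$ and $\fF$, with $\ev_y\circ\pi=\ev_u$. It extends to a map $\widehat R\to\C((t))[[Y-y]]$. So it suffices to find $\chi$ with $\chi J\subseteq\fF$ and $\pi(\chi)\neq0$.

Let $\kappa=m-\frac12$. Fix $p>2m$ so large that $\pi(U_j)\in\cO_{p,\kappa}$, that $h$ and the coefficients of all $AU_i$, $BU_i$, $a_i$, $b_i$, $\varphi_i$ occurring above lie in $O_p$, and that the lowest coefficients of the nonzero $a_i$ are units. The $R_2$-module $J_2/J_2^2$ is free on the $Z_i$. Let $N$ be the set of its elements with coefficients in $O_p$. It is stable under $A$ and $B$.

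By Lemma~\ref{lem:graph}, $AZ_i\equiv a_iZ_i\pmod{t^mJ_2}$. Also $BZ_i\equiv b_iZ_i\pmod{t^mJ_2}$, because $b_i\in(a_i,t^m)$ makes $b_i\varphi_i$ divisible by $t^m$, and $B\varphi_i$ is divisible by $t^m$ as well. Thus on $N$ we have
\[
A=\Lambda+E,\qquad B=\Lambda'+E',\qquad\Lambda=\diag(a_i),\quad\Lambda'=\diag(b_i),
\]
where $E$ and $E'$ raise the order by $m$. Here $\ord a_i\leq m-1$, and $b_i/a_i\equiv1\pmod t$ by (N2).

It follows that $A=(1+E\Lambda^{-1})\Lambda$ is bijective on $N[1/t]$, and that $A^{-1}$ lowers the order by at most $m-1$. It also follows that $B=(1+T)A$, where $T$ raises the order by one and commutes with $A$. Therefore
\[
p\eta=\sum_{k\geq1}(-1)^{k-1}\frac pk\bigl(1-h^{k-1}(1+T)^k\bigr)A^k .
\]

The terms with $v_p(k)=1$ sum to $\Theta A^p$, where $\Theta-(1-h^{p-1})$ raises the order by one. By Lemma~\ref{lem:primes}, $\Theta$ is an automorphism of $N$. The other terms sum to $p\Theta'$, where $\Theta'$ maps $N$ into $\sum\cO_{p,\kappa}Z_i$. Indeed, $A^k$ raises the order by $k$, and $v_p(k)\leq\lfloor k/\kappa p\rfloor$ whenever $v_p(k)\geq2$.

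Put $q=p(m-1)$. Then $\xi_i=A^{-p}\Theta^{-1}(t^qZ_i)$ lies in $N$, and
\[
t^qZ_i+p\Theta'\xi_i=p\eta\xi_i .
\]
The right side lifts to an element of $\fF R_1$. So there is a matrix $M$ over $R_1$, congruent modulo $J_2$ to $t^q+pM'$ with $M'$ over $\cO_{p,\kappa}$, such that the entries of $MZ$ lie in $\fF R_1$. Let $\chi\in R$ lift $\det M$. Cramer's rule and $J_1\subseteq\fF$ give $\chi J\subseteq\fF$.

Finally,
\[
\pi(\chi)=t^{rq}+\sum_{k=1}^rp^kt^{(r-k)q}c_k,\qquad c_k\in\cO_{p,\kappa}.
\]
The $k$-th summand contributes to the coefficient of $t^{rq}$ a number of absolute value at most $p^{-k+\lfloor k(m-1)/\kappa\rfloor}<1$. Hence $\pi(\chi)\ne0$.
\end{proof}

\section{Convergence of formal solutions}
\label{sec:convergence}

Automorphisms of $\C$ act on series coefficientwise. They take algebraic normal systems to algebraic normal systems, possibly for a different $h$.

\begin{theorem}\label{thm:convergence}
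If $u$ is a solution of an algebraic normal system, then $\iota(u)$ converges for some automorphism $\iota$ of $\C$.
\end{theorem}

Write $[g]_j$ for the coefficient of $t^j$ in $g$, and use the maximum norm for tuples. Say that $u$ has \emph{class $a$} if $|[u]_j|\leq C^jj!^a$ for some $C$. We first show that $u$ has class $1/m$, and then pass to the Borel transform.

\subsection{Growth of the coefficients}
\label{sec:growth}

Let $a\geq1/m$. A \emph{weight} is a sequence $W_j=j!^ar_1\cdots r_j$, where $1\leq r_1\leq r_2\leq\cdots$ and $r_j\to\infty$.

\begin{lemma}\label{lem:weight}
If $u$ does not have class $a$, there is a weight with $|[u]_j|\leq W_j$ for all $j$, with equality infinitely often. If $u$ has class $a+\varepsilon/2$, we can arrange that $r_j=O(j^\varepsilon)$.
\end{lemma}

\begin{proof}
Choose nondecreasing $\rho_j\geq1$ with $(|[u]_j|/j!^a\rho_1\cdots\rho_j)^{1/j}\to0$. In the second case take $\rho_j=j^\varepsilon$. Put $r_0=1$. Given $r_1,\ldots,r_k$, continue the sequence by $r_j=\max(r_k,\theta\rho_j)$. The inequalities $|[u]_j|\leq W_j$ for $j>k$ hold for large $\theta$ and fail for $\theta=0$.

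Take the least $\theta$ for which they hold. Since $|[u]_j|/W_j\to0$ uniformly for nearby values of $\theta$, there is equality at some $k'>k$. Keep the $r_j$ with $j\leq k'$ and repeat. The successive values of $\theta$ do not increase, so $r_j=O(\rho_j)$. Also $r_j\to\infty$, as $u$ does not have class $a$.
\end{proof}

Fix a weight. Let $\cG_N$ be the space of $g\in\C[[t]]$ with $[g]_j=O(W_{j-N})$ as $j\to\infty$. Every $\cG_N$ contains the convergent series. Give $\cG=\cG_0$ the norm $\sup|[g]_j|/W_j$, and let $\cG^+$ consist of its elements without constant term. We record three facts.

\smallskip
(G1) \emph{The space $\cG$ is a Banach algebra, and the product of two of its elements of order at least $N$ lies in $\cG_N$.} Indeed, for $N\leq i\leq j/2$,
\[
W_iW_{j-i}\leq W_NW_{j-N}\Bigl(\tbinom jN\big/\tbinom ji\Bigr)^a,
\]
and the sum of the last factors over these $i$ is bounded independently of $j$.

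\smallskip
(G2) \emph{Convergent series in $t$ and elements of $\cG^+$ define elements of $\cG$.} Multiplication by $t$ is compact, and it has spectral radius zero since $\|t^kg\|\leq\|g\|/W_k$. By (G1), $\cG^+\cG^+\subseteq t\cG$. So all elements of $\cG^+$ have spectral radius zero.

\smallskip
(G3) \emph{Convergent power series in $\delta$ are bounded on each $t^N\cG$. If $a>1/m$, then $\delta^k\cG\subseteq t\cG$ for large $k$.} We have $[\delta g]_{j+m}=-(j/m)[g]_j$, so $\delta$ is a weighted shift whose weights tend to zero. For the second claim, $[\delta^kg]_j=O(j^{k-a(km-1)}W_{j-1})$.

\smallskip
Let $\M=\varprojlim\cG/\cG_N$. This is a torsion-free, $t$-adically separated $\C[[t]]$-module. Let $\nabla:\cG\to\M$ be the natural map. It kills the convergent series. Splitting each factor into its terms of order less than $N$ and the rest, and using (G1), gives $\nabla(fg)=f\nabla g+g\nabla f$. In the same way, Taylor's formula at the truncation of $u$ gives
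\begin{equation}\label{eq:chain}
\nabla\bigl(g(u)\bigr)=\sum_i\frac{\partial g}{\partial U_i}(u)\,\nabla u_i
\end{equation}
for convergent $g\in R$, provided that $u\in\cG^n$.

Assume that $u\in\cG^n$. Let $\cA$ be the set of $g\in R$ such that every partial derivative $g'$ of $g$ in $U$, of any order, has $g'(u)\in\cG$ and satisfies~\eqref{eq:chain}. This is a ring which is stable under the $\partial/\partial U_i$ and contains the convergent series.

\begin{lemma}\label{lem:tame}
If $a>1/m$, then $\fF$ is generated by elements of $\cA$.
\end{lemma}

\begin{proof}
By continuity, $\fF$ is generated by the $\Phi g$ with $g$ a polynomial. We show that these lie in $\cA$.

Fix $k$. The ideal $(V)$ is stable, since $u$ is a solution. Let $\mathcal E=\bigoplus_{|I|<k}\cG V^I\subseteq R/(V)^k$. By (G2) and (G3), $A$ and $B$ are bounded on $\mathcal E$. Let $D$ be either of them. By (N1), $D$ is diagonal on $\mathcal E/\cG^+\mathcal E$, say with eigenvalue $c_I$ on $V^I$. Put $Q(D)=\prod(D-c)$, the product being over the distinct $c_I$.

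The operator $Q(D)$ maps $\mathcal E$ into $\cG^+\mathcal E$. Since $\cG^+\cG^+\subseteq t\cG$, the operator $D$ preserves each summand $(\cG^+/t\cG)V^I$ of $\cG^+\mathcal E/t\mathcal E$. There $D-c_I$ acts as a convergent power series in $\delta$ without constant term, and so is nilpotent by (G3). Thus a power of $Q(D)$ maps $\mathcal E$ into $t\mathcal E$. Also $D(t^Ne)\equiv t^NDe\pmod{t^{N+1}\mathcal E}$. Hence, for each $N$, some power of $Q(D)$ maps $\mathcal E$ into $t^N\mathcal E$.

In particular a power of $Q(D)$ is compact, by the closed graph theorem and (G2). It has no nonzero eigenvalue, because it raises the order in $R/(V)^k$. So the spectrum of $D$ on $\mathcal E$ is the finite set of the $c_I$.

Let $\Pi_D$ be the spectral projection for the eigenvalue $0$. By holomorphic functional calculus,
\[
1-\Pi_A\Pi_B\bigl(1-L_1(A)+L_h(B)\bigr)
\]
is a bounded operator on $\mathcal E$. It equals $\Phi$, as one sees in the finite-dimensional quotients $R/(t^N,(V)^k)$. Modulo any power of $Q(D)$, a holomorphic function of $D$ is a polynomial. So for each $N$ there is a polynomial $P$ with $(\Phi-P(A,B))\mathcal E\subseteq t^N\mathcal E$.

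The series $P(A,B)g$ converges. Therefore the derivatives of $\Phi g$ of order less than $k-1$ take values in $\cG$ at $u$ and satisfy~\eqref{eq:chain} modulo $t^N\M$. Since $N$ and $k$ are arbitrary, $\Phi g\in\cA$.
\end{proof}

The series defining $J$ need not lie in $\cA$. The next lemma shows that they nevertheless constrain $\nabla u$.

\begin{lemma}\label{lem:tangent}
If $a>1/m$ and $g\in J$, then $\sum_i(\partial g/\partial U_i)(u)\,\nabla u_i=0$.
\end{lemma}

\begin{proof}
Let $\mathfrak a$ be the set of elements of $\cA$ vanishing at $u$. By~\eqref{eq:chain} they satisfy the stated identity. Choose $g_1,\ldots,g_s\in\mathfrak a$ whose gradients at $u$ form a basis, over $\C((t))$, of the span of all gradients from $\mathfrak a$. Then $S=\widehat R/(g_1,\ldots,g_s)$ is a power series ring over $\C((t))$. We will show that $g$ vanishes in $S$. Its gradient then lies in that span, and the lemma follows because $\M$ is torsion-free.

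First, $\mathfrak a$ vanishes in $S$. To see this, consider the derivations sending $f$ to the minors of size $s+1$ of the Jacobian matrix of $(g_1,\ldots,g_s,f)$. They preserve $\cA$ and kill the $g_l$, and they generate the derivations of $S$. By the choice of the $g_l$ they preserve $\mathfrak a$. So an element of $\mathfrak a$ has zero Taylor series in $S$.

Let $f_l\in\cA$ be finitely many generators of $\fF$. For new variables $Y$, put
\[
S_k=S[Y]\big/\bigl((Y)^k,\ f_l(V+Y)\bigr).
\]
As an $S$-module, $S_k$ is the cokernel of a matrix with entries in $\cA$. Every minor of this matrix which vanishes at $V=0$ lies in $\mathfrak a$, and so vanishes in $S$. Thus $S_k$ is a free $S$-module.

The Taylor map $\tau:f\mapsto f(V+Y)$ is a ring homomorphism $\widehat R\to S_k$ killing $\fF$. So $\tau(\chi)\tau(g)=0$, with $\chi$ as in Theorem~\ref{thm:formal}. Suppose that $g\neq0$ in $S$. Then $\tau(g)$ is a unit over the fraction field of $S$, so $\tau(\chi)=0$ by freeness. Setting $V=0$ gives $\chi\in\fF\widehat R+(V)^k$. This holds for all $k$, so $\chi\in\fF\widehat R$, a contradiction.
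\end{proof}

\begin{prop}\label{prop:gevrey}
Every solution $u$ of an algebraic normal system has class $1/m$.
\end{prop}

\begin{proof}
We use twice that $\delta$ is the product of $D_1$ and a convergent power series in $\delta$.

Suppose first that $u$ does not have class $a$, for some $a>1/m$. Take the weight of Lemma~\ref{lem:weight}. If $i$ is not central, Lemma~\ref{lem:tangent} applied to $U_i-\varphi_i$ gives $\nabla u_i\in t\M$. So $u_i\in\cG_1$. If $i$ is central, then $D_1u_i\in t^m\cG$ by (N1) and (G2). So $\delta u_i\in t^m\cG$ by (G3), that is, $j[u_i]_j=O(W_j)$. In both cases $[u_i]_j=o(W_j)$, contrary to the choice of the weight.

Thus $u$ has class $a$ for every $a>1/m$. Suppose that it does not have class $1/m$. Take the weight of Lemma~\ref{lem:weight} with $a=1/m$ and $r_j=O(j^{1/m^2})$. Then $W_{j+m-1}=o(j)W_j$. By (N1), $(D_1-a_i(0))u_i\in t\cG$. If $a_i(0)\neq0$, then $u_i\in t\cG$ by (G3). If $a_i(0)=0$, then $\delta u_i\in t\cG$, so $j[u_i]_j=O(W_{j+m-1})$. Again $[u_i]_j=o(W_j)$ in both cases, a contradiction.
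\end{proof}

\subsection{The Borel transform}
\label{sec:borel}

Put
\[
P_i(\omega)=e^\omega-1-a_i(0),\qquad Q_i(\omega)=(e^{h\omega}-1)/h-b_i(0),
\]
where $Q_i(\omega)=\omega-b_i(0)$ if $h=0$. We use two classical theorems~\cite{Baker}. If $\omega\neq0$, then $\omega$ and $e^\omega$ are not both algebraic (Hermite--Lindemann). If moreover $h$ is algebraic and irrational, then $e^\omega$ and $e^{h\omega}$ are not both algebraic (Gelfond--Schneider).

\begin{lemma}\label{lem:symbols}
After applying an automorphism of $\C$, we may assume that $P_i$ and $Q_i$ have no common zero $\omega\ne0$, and that for some $c>0$,
\[
\max(|P_i(\omega)|,|Q_i(\omega)|)\geq c\,|\Re\omega|/|\omega|\qquad(|\omega|\geq1).
\]
\end{lemma}

\begin{proof}
Put $\mu_i=1+a_i(0)$ and $\nu_i=1+hb_i(0)$. Consider the variety of homomorphisms from $\Q[h,a_i(0),b_i(0),\mu_i^{-1},\nu_i^{-1}]$ to $\C$, and a small ball $O$ in its smooth locus. If $h$ is transcendental, choose $O$ so that $h$ is nowhere real on it. Algebraic points are dense in $O$. The injective homomorphisms form a residual set, and each extends to an automorphism of $\C$.

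Let $\omega$ be a branch of $\log\mu_i$ on $O$ which is not identically zero. By the two theorems, $Q_i(\omega)\neq0$ at every algebraic point where $\omega\ne0$. So $Q_i(\omega)$ vanishes only on a nowhere dense set.

Next suppose that $h$ is real and nonzero on $O$, hence constant and algebraic. If $|\nu_i|=|\mu_i|^h$ identically, then Gelfond--Schneider gives $|\mu_i|=1$ at algebraic points, and so everywhere. Otherwise this equality holds only on a nowhere dense set. By Baire's theorem, some injective homomorphism avoids all these countably many sets. This gives the first claim.

For the second, we have $|P_i|\geq c\min(1,|\Re\omega-\log|\mu_i||)$. For $h\neq0$ we also have $|Q_i|\geq c\min(1,|\Re(h\omega)-\log|\nu_i||)$. So the maximum is bounded below for large $\omega$, unless $h\ne0$ and the lines $\Re\omega=\log|\mu_i|$ and $\Re(h\omega)=\log|\nu_i|$ coincide. In that case $h$ is real and, by our choice, the common line is the imaginary axis. The bound follows for large $\omega$, and on compact sets it follows from the first claim.
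\end{proof}

We return to the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:convergence}]
Apply the automorphism of Lemma~\ref{lem:symbols}. By Proposition~\ref{prop:gevrey}, the Borel transform
\[
\widehat u(\omega)=\sum_{j\geq1}[u]_j\,\frac{\omega^{j/m-1}}{\Gamma(j/m)}
\]
converges for $0<|\omega|<\rho_*$ on the $m$-fold cover, for some maximal $\rho_*>0$.

Write $AU_i=a_i(0)U_i+tG_i$ and $BU_i=b_i(0)U_i+tG_i'$, with $G_i,G_i'$ convergent. For $|\zeta|<\rho_*$ and $s\in(0,1]$, put
\[
v_\zeta(s)=\zeta\widehat u(s\zeta),\qquad t_\zeta(s)=\zeta^{1/m}s^{1/m-1}/\Gamma(1/m).
\]
We work in the convolution algebra $L^1[0,1]$. The norms $\|v\|_\lambda=\int_0^1|v|e^{-\lambda s}ds$ are submultiplicative, and for each $v$ they tend to zero as $\lambda\to\infty$. So convergent series can be evaluated on any elements of this algebra. The Borel transform takes products to convolutions and $\delta$ to $-\omega$. Hence
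\begin{equation}\label{eq:borel}
P_i(-s\zeta)v_{\zeta,i}=t_\zeta*G_i(t_\zeta,v_\zeta),\qquad Q_i(-s\zeta)v_{\zeta,i}=t_\zeta*G_i'(t_\zeta,v_\zeta).
\end{equation}
Indeed, both sides are holomorphic in $\zeta^{1/m}$ and have the same Taylor series at zero. Fix $0<\varepsilon<1$ such that all $G_i,G_i'$ converge absolutely on the closed polydisc of radius $2\varepsilon$.

\smallskip
\emph{Step 1: $\rho_*=\infty$.} Suppose not, and let $|\omega_0|=\rho_*$. For each $i$, choose one of the two equations~\eqref{eq:borel} whose multiplier is nonzero at $s\zeta=\omega_0$. Choose $s_0<1$ and a neighborhood of $\omega_0$ such that, for $\zeta$ in it, $s_0|\zeta|<\rho_*$ and the chosen multipliers are bounded below on $[s_0,1]$.

Define $\mathcal T_\zeta(v)$ to be $\zeta\widehat u(s\zeta)$ on $[0,s_0]$. On $(s_0,1]$, define it to be the chosen right sides, evaluated at $v$ and divided by their multipliers. We have $\|t_\zeta\|_\lambda\leq(|\zeta|/\lambda)^{1/m}$. So for all large $\lambda$, the map $\mathcal T_\zeta$ is a contraction of the ball $\|v\|_\lambda\leq\varepsilon$, uniformly in $\zeta$. Its fixed point is holomorphic in $\zeta$ and independent of $\lambda$. For $|\zeta|<\rho_*$ it equals $v_\zeta$, which lies in the ball when $\lambda$ is large.

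The integral of the fixed point over $[0,1]$ therefore continues
\[
F(\zeta)=\int_0^\zeta\widehat u=\sum_j[u]_j\frac{\zeta^{j/m}}{\Gamma(1+j/m)}
\]
across $\omega_0$. As $\omega_0$ was arbitrary, this contradicts the maximality of $\rho_*$.

\smallskip
\emph{Step 2: a bound off the imaginary axis.} Fix $\theta$ with $\gamma=|\cos\theta|>0$, and put
\[
N(\rho)=\max_i\int_0^\rho|\widehat u_i(re^{i\theta})|e^{-\lambda r}dr .
\]
Then $N(1)\leq C\lambda^{-1/m}$. For $r\geq1$ we use at each point the equation with the larger multiplier. By Lemma~\ref{lem:symbols}, as long as $N(\rho)\leq\varepsilon$ and $\lambda^{-1/m}\leq\varepsilon$, we get
\[
N(\rho)\leq C\gamma^{-1}\lambda^{-1/m},
\]
with $C$ independent of $\theta$ and $\rho$. Take $\lambda=C_1\gamma^{-m}$, with $C_1$ so large that the right side is at most $\varepsilon/2$. By continuity, $N(\rho)\leq\varepsilon$ for all $\rho$. Thus
\[
\log|F(\omega)|\leq C_1|\omega|^{m+1}|\Re\omega|^{-m}.
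\]

\smallskip
\emph{Step 3: $F$ has exponential type.} This is Domar's argument. For $\rho\geq1$, let $\ell(\omega)$ be the maximum of $\rho^{-1}\log|F(\rho\omega)|$ over the $m$ branches. It is subharmonic, and $\ell\leq C_2|\Re\omega|^{-m}$ on $|\omega|\leq2$.

Suppose that $\ell(\omega_0)\geq T$ with $|\omega_0|\leq1$. The set where $\ell\geq T/2$ lies in a strip of half-width $w=(2C_2/T)^{1/m}$. This strip fills less than a quarter of the disc of radius $10w$ about $\omega_0$. By the mean value inequality, that disc contains a point where $\ell\geq2T$. Repeat this argument. If $T$ exceeds a constant depending only on $C_2$ and $m$, the radii sum to less than one. Then $\ell$ is unbounded above on $|\omega|\leq2$, which is absurd.

Hence $\log|F(\omega)|\leq C_3|\omega|$ for $|\omega|\geq1$. Cauchy's estimate on $|\omega|=j$ gives
\[
|[u]_j|\leq\Gamma(1+j/m)\,j^{-j/m}e^{C_3j}\leq C_4^j .\qedhere
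\]
\end{proof}

\section{Independence and concrete examples}
\label{sec:examples}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first show that $\cS_{h_1}\cap\cS_{h_2}=\Kalg$. After rescaling $x$, the pair is $(1,h)$ with $h$ zero or irrational. Suppose that the intersection is larger. Proposition~\ref{prop:normal} gives an algebraic normal system with a solution $u$ such that $u_1\in\cS_1$ is transcendental. By Theorem~\ref{thm:convergence}, some $\iota(u_1)$ converges. It still lies in $\cS_1$ and is transcendental, contrary to Theorem~\ref{thm:convergent}.

Now argue by induction on $k\geq2$, numbering so that $h_1\ne0$. Let $L=\cS_{h_2}$, and let $F$ be the compositum of $\Kalg$ and the $\cS_{h_i}$ with $i\geq3$. Let $\Omega\subseteq\cS_{h_1}$ be an algebraically closed, $\sigma_{h_1}$-stable extension of $K$ of finite transcendence degree.

There is a least algebraically closed field $L_0$, with $\Kalg\subseteq L_0\subseteq L$, over which $\Omega F$ is algebraically independent from $L$. It is obtained from the field of definition of the ideal of relations of $\Omega F$ over $L$. By induction, $F$ is independent from $L$ over $\Kalg$. Also, the transcendence degree of $\Omega$ over $FL$ is already attained over $FL'$ for some finitely generated $L'\subseteq L$. So $L_0$ is algebraic over $KL'$, and has finite transcendence degree.

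The shift $\sigma_{h_1}$ preserves $\Omega$, $F$ and $L$, hence also $L_0$. Thus $L_0\subseteq\cS_{h_1}\cap\cS_{h_2}=\Kalg$. The fields $\Omega$ exhaust $\cS_{h_1}$, so $\cS_{h_1}F$ is independent from $L$ over $\Kalg$. The inductive hypothesis for $h_1,h_3,\ldots,h_k$ completes the proof.
\end{proof}

For recurrences in solved form we recover the exact dichotomy of the linear theory.

\begin{cor}\label{cor:explicit}
Let $f\in\cP$ satisfy $f(x+r)\in K\bigl(f(x),\ldots,f(x+r-1)\bigr)$ for some $r\geq1$. Then either $f$ is rational, or $f$ is transcendental over the compositum of $\cS_0$ and all the $\cS_h$ with $h\notin\Q$.
\end{cor}

\begin{proof}
By Remark~\ref{rk:finite}, $\cS_h$ depends only on $\Q h$. So by Theorem~\ref{thm:main} it suffices to show that an algebraic $f$ is rational. In that case $E=K(f,\ldots,\sigma_1^{r-1}f)$ is finite over $K$ and $\sigma_1E\subseteq E$, whence $\sigma_1E=E$. The branch locus of $E/K$ in $\C$ is finite and invariant under translation by one, so it is empty. Thus $E=K$.
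\end{proof}

\begin{example}
Consider the first discrete Painlev\'e equation in the form
\[
y(x+1)+y(x)+y(x-1)=x/y(x).
\]
It can be written as $3y^2+y\,(\sigma_1-2+\sigma_{-1})y=x$. The operator in parentheses lowers degrees by two, so there is a unique solution $y=\sqrt{x/3}+\cdots$ in $\cP$. It is not rational, so it is transcendental by Corollary~\ref{cor:explicit}.

For every $h\notin\Q$, the series $y(x+kh)$ with $k\in\Z$ are therefore algebraically independent over $K$. Moreover $y(x/h)\in\cS_h$ for $h\neq0$. So, for instance,
\[
y(x),\quad y(\sqrt2\,x),\quad y(\sqrt3\,x),\quad y(\pi x),\quad y(ix)
\]
are algebraically independent over the field of all differentially algebraic series.
\end{example}

Li and Scanlon obtain the following conclusion for minimal types which are orthogonal to their transforms. For series, that hypothesis is not needed.

\begin{cor}
Let $f\in\cP$ have minimal type over $\Kalg$ relative to $\operatorname{DCF}_0$, and let $h\neq0$. Then the sequence $(\sigma_h^if)_{i\in\Z}$ is independent over $\Kalg$ relative to $\operatorname{DCF}_0$.
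\end{cor}

\begin{proof}
Otherwise, by minimality, some $\sigma_h^\ell f$ is algebraic over the differential field generated over $K$ by $f,\ldots,\sigma_h^{\ell-1}f$. The algebraic closure of that field has finite transcendence degree and is stable under $\sigma_h$. So $f\in\cS_0\cap\cS_h=\Kalg$, a contradiction.
\end{proof}

\section{Counterpoint for other coefficients and other operators}
\label{sec:counterpoint}

The arithmetic in Section~\ref{sec:formal} cannot be replaced by local analysis.

\begin{example}\label{ex:divergent}
The divergent series
\[
f=-\sum_{k\geq0}\left(-\tfrac12\right)^kk!\,x^{-(k+1)/2}
\]
solves $f'=x^{-1/2}f+x^{-1}$. Integrating this equation from $x$ to $x+h$ gives, for every $h$,
\[
f(x+h)=e^{2\sqrt{x+h}-2\sqrt x}f(x)+g_h(x),
\]
where both coefficients are convergent Puiseux series. So Theorem~\ref{thm:convergence} fails for equations whose coefficients are merely convergent. Here the multiplier has arbitrarily large primes in the denominators of its coefficients, in violation of (N3).
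\end{example}

The analogous statements for the other classical operators are false as they stand. The series $f=e^x$ satisfies $f(2x)=f(x)^2$ and $f(3x)=f(x)^3$. The $q$-expansion of the modular function $j$ is algebraically dependent with $j(q^n)$ for every $n$. For dilations and Mahler operators one should therefore expect a classification of the exceptions, in terms of algebraic groups and modular forms. The methods of this paper do not provide one.

\end{document}
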